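# Classification of neck pinch rates for Lagrangian mean curvature flow in dimensions $n\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study singularities of zero-Maslov Lagrangian mean curvature flow in $\mathbb C^n$, $n\ge3$, at which one tangent flow is a transverse pair of planes with the same angle. Recent works found a Lawlor neck along a sequence of times, and constructed symmetric examples with curvature of order $(T-t)^{-K/2}$.

We classify the rates of these singularities without any symmetry assumption. The tangent flow is unique, and the radius $\lambda(t)$ of the neck lies in one of three regimes. It is *logarithmic*, $\lambda\sim\sqrt{T-t}\,|\log(T-t)|^{-1/(n-2)}$, or *quantized*, $\lambda\sim(T-t)^{K/2}$ for an integer $K\ge2$, or *exotic*, smaller than every power of $T-t$.

The proof adapts a scheme of Jeong, Kim, Kim and Kwon for the Calogero–Moser derivative NLS. In the last two regimes, the jump of the Liouville potential across the neck has a Taylor expansion at the singular time, and its first nonzero coefficient selects the rate.

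## 1. Introduction

We consider the *Lagrangian mean curvature flow*
$$\partial_tF=H,\qquad F_t:M^n\to\mathbb C^n,\quad 0\le t<T,\tag{LMCF}$$
where $F_t$ is a Lagrangian immersion with image $L_t$, mean curvature $H$ and second fundamental form $A$. In the program of Thomas, Yau and Joyce [7], this flow breaks a Lagrangian into special Lagrangian pieces. The basic singularity is the *neck pinch*, in which a small neck joining two transverse sheets collapses to a point. In this paper we determine how fast such a neck can collapse when $n\ge3$.

### 1.1. Lagrangian mean curvature flow

Let $\Omega=dz_1\wedge\dots\wedge dz_n$. The flow is *zero-Maslov* if $\Omega|_{L_t}=e^{i\theta}\mathrm{vol}$ for a real-valued function $\theta$. Then
$$H=J\nabla\theta,\qquad \partial_t\theta=\Delta\theta.$$
It is *rational* if the periods of the Liouville form $\alpha=\sum(x_kdy_k-y_kdx_k)$ form a discrete subgroup of $\mathbb R$. This includes exact Lagrangians, and it is preserved by the flow.

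Lagrangians with constant $\theta$ are called special, and they are static. The *Lawlor necks* [9] are exact special Lagrangian copies of $S^{n-1}\times\mathbb R$ asymptotic to two transverse planes. For $n\ge3$, a pair of planes determines its neck, when there is one, up to dilation.

### 1.2. Neck pinch singularities

Neves [13] proved that tangent flows of zero-Maslov flows are unions of special Lagrangian cones. For surfaces, Lotay, Schulze and Székelyhidi [12] proved that a tangent flow given by two transverse planes is unique, and they found Lawlor necks at smaller scales. Székelyhidi [16] introduced nondegenerate neck pinches of surfaces, and Lotay and Oliveira [11] showed that the mean curvature blows up at them.

In higher dimensions, Li and Székelyhidi [10] proved uniqueness for multiplicity-one cones with smooth connected link. Under further hypotheses they also obtained a Lawlor neck from a pair of planes. The recent preprint [18] obtains such a neck, along a sequence of times, for all closed rational flows with $n\ge3$.

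On the constructive side, Stolarski and Su [15] found $SO(n)$-invariant neck pinches with $\sup|A|\sim(T-t)^{-K/2}$, for every integer $K\ge2$ (with $K\le4$ if $n=3$). These works do not say which rates a general neck pinch can have. We answer that question.

### 1.3. Main result

**Assumption 1.1** (Neck pinch). Let $n\ge3$, and let $L_t$ be a rational zero-Maslov solution of (LMCF). It is either closed, or properly immersed with bounded area ratios, bounded angle, and bounded curvature on compact time intervals. The curvature is unbounded in every neighborhood of $(x_0,T)$. One tangent flow at $(x_0,T)$ is the multiplicity-one union $P_+\cup P_-$ of two transverse planes. Along the same rescalings, $\theta$ converges in $L^2_{\rm loc}$ to a single constant.

Once the tangent flow is known to be unique, $F_t^{-1}(\bar B_{\sqrt{T-t}}(x_0))$ has two boundary spheres for $t$ close to $T$. We define the *neck radius* $\lambda(t)$ as the infimum of the radii of balls in $\mathbb C^n$ that meet every path in this set joining the two spheres.

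**Theorem 1.2** (Classification of neck pinch rates). *Under Assumption 1.1, the tangent flow at $(x_0,T)$ is unique, and exactly one of the following holds as $t\to T$.*

(1) **Logarithmic regime.** $\lambda(t)\sim\sqrt{T-t}\,|\log(T-t)|^{-\frac1{n-2}}$.

(2) **Quantized regime.** $\lambda(t)\sim(T-t)^{K/2}$ *for an integer $K\ge2$.*

(3) **Exotic regime.** $\lambda(t)\lesssim_N(T-t)^N$ *for every $N$.*

To pass to the curvature, fix a small $r_0>0$ and let $\mathcal A(t)=\sup_{L_t\cap B_{r_0}(x_0)}|A|$. We say that the singularity *has a Lawlor blow-up* if, for some $s_i\to T$, $w_i\to x_0$ and $r_i\to0$, the rescalings $r_i^{-1}(L_{s_i}-w_i)$ converge smoothly on compact sets to a Lawlor neck asymptotic to $P_+\cup P_-$.

**Theorem 1.3** (Curvature). *Under Assumption 1.1, we have $\mathcal A\gtrsim\lambda^{-1}$ in regimes (1) and (2), and $(T-t)^N\mathcal A(t)\to\infty$ for every $N$ in regime (3).*

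*Suppose also that the singularity has a Lawlor blow-up. Then in regimes (1) and (2) there are points $p(t)$ and scales $r(t)\sim\lambda(t)$ such that $r(t)^{-1}(L_t-p(t))$ converges smoothly to a Lawlor neck as $t\to T$. Moreover $\mathcal A\sim\lambda^{-1}$, and in regime (2)*
$$\mathcal A(t)=(\ell+o(1))(T-t)^{-K/2}\qquad\text{for some }\ell\in(0,\infty).$$

The main theorem of [18] states that a closed flow satisfying Assumption 1.1 has a Lawlor blow-up. This gives the following consequence, the only statement here that depends on [18].

**Corollary 1.4.** *For a closed flow satisfying Assumption 1.1, either $\mathcal A\sim(T-t)^{-1/2}|\log(T-t)|^{1/(n-2)}$, or $(T-t)^{K/2}\mathcal A$ has a finite positive limit for an integer $K\ge2$, or $\mathcal A$ grows faster than every power of $(T-t)^{-1}$.*

### 1.4. Comments on Theorem 1.2

*Remark 1.5 (Quantized rates).* The theorem is a converse to [15]. The exponents found there under symmetry are the only power laws that can occur, with or without symmetry. To our knowledge, no classification of these rates was known.

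*Remark 1.6 (Method).* The scheme comes from the classification of Calogero–Moser blow-up by Jeong, Kim, Kim and Kwon [6]. They control the radiation through nonlinear variables that solve a linear equation along the flow. They then expand a power of the scale, $\lambda^{1/2}e^{i\gamma}$, in a Taylor series at the blow-up time. The expansion can be continued because its errors vanish with the scale. Here the linear equation is the heat equation on $L_t$, and the quantity that we expand is comparable to $\lambda^2$.

Several other ingredients are borrowed. The use of the Liouville potential and of the isoperimetric inequality is due to Neves [13]. That the neck is driven by the difference of the angles of the two sheets is part of Joyce's picture [7], and the slow decay of this difference is central in [12, 16]. Lemma 2.1(3) uses Alekseev's nonlinear variation of constants, and Section 5 uses a summation of Łojasiewicz–Simon type.

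*Remark 1.7 (A related problem).* The logarithmic law is also a melting rate of a ball of ice in $\mathbb R^n$ [3]. Radial singularities of the Stefan problem were recently classified in [8].

*Remark 1.8 (What is not proved).* We neither construct nor exclude the exotic regime. In the logarithmic regime we prove two-sided bounds, but we do not compute the constant or construct examples. The restriction $n\ge3$ is needed for the convergence of the integral in (3.7).

### 1.5. Strategy of the proof

*1. Filling the neck.* At each dyadic scale $\rho_j$ we cut the neck out of a moving ball of radius $\mu_j$ and fill in the two sheets. Flowing the filled sheets separately gives two smooth flows. Their potentials differ by a smooth function $\zeta_j(t)$ at their intersection point.

*2. Outer estimates.* The linearization of the flow is the heat equation on the flow, so Huisken's formula bounds the effect of the filling with no loss. At scale $\rho_j$, the relative error is $(\mu_j/\rho_j)^n$.

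*3. Modulation estimates.* A Dirichlet principle on the neck shows that the ball can be made smaller unless $|\zeta_j|\gtrsim\mu_j^2$. The error of Step 2 is therefore superlinear in $\zeta_j$.

*4. Identification of the rates.* If $\zeta_j'(0)$ dominates, the dissipation of $\theta$ through the neck gives the logarithmic law. Otherwise the Taylor coefficients of $\zeta_j$ converge one after another, and the first nonzero limit gives $K$.

**Organization of the paper.** Section 2 contains preliminaries. Section 3 sets up the decompositions, and Section 4 proves the modulation estimates. Section 5 closes the bootstrap. The theorems are proved in Section 6. The proof of the neck lemma is postponed to Section 7.

## 2. Notation and preliminaries

### 2.1. Notation

We write $a\lesssim b$ for $|a|\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. The cutoff $\chi$ equals $1$ on the unit ball and vanishes outside the ball of radius $2$. The symbol $\partial^k$ stands for any derivative of parabolic order $k$, with $\partial_t$ counted twice. Integrals over $L_t$, and connectedness, always refer to $M$. We denote the heat kernel of $\mathbb R^n$ by $\Gamma_t$, and set
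$$\Phi_{w,s}(z,t)=(4\pi(s-t))^{-n/2}e^{-|z-w|^2/4(s-t)}.$$

We move $(x_0,T)$ to $(0,0)$ and rotate so that the limiting angle is $0$. Write $P_\pm=U_\pm\mathbb R^n$ with $U_\pm\in SU(n)$. Each plane has its own coordinates $z=U_\pm(x+iy)$, and $z_\pm$ denotes the $x$-coordinate of $z$. The *graph* of a function $f$ on $P_\pm$ is $\{y=\nabla f(x)\}$. Its angle is $G(D^2f)=\operatorname{tr}\arctan D^2f$.

We fix $\varepsilon_0>0$, small in terms of $n$ and $P_\pm$. In particular, two entire graphs over $P_+$ and $P_-$ with Hessians at most $\varepsilon_0$ meet at exactly one point, uniformly transversally.

### 2.2. Preliminaries

*Monotonicity and regularity.* We use Huisken's weighted monotonicity formula [4, 2]. For a bounded solution of $\partial_tv=\Delta v$ and $s<t$, it gives
$$|v|(z,t)\le\int_{L_s}|v|\,\Phi_{z,t},\qquad \frac d{dt}\int_{L_t}v^2\Phi_{0,0}\le-2\int_{L_t}|\nabla v|^2\Phi_{0,0}.\tag{2.1}$$
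It also bounds the area ratios of $L_t$ uniformly.

White's theorem [17] bounds the curvature of a smooth flow wherever its Gaussian density ratios are close to $1$. So if smooth flows converge as measures to a static limit, the convergence is smooth, up to the final time, wherever the limit is smooth with multiplicity one. The flows also eventually avoid every compact set disjoint from the limit.

*Potentials.* Where $\alpha$ is exact on a connected part of $L_t$, it has a primitive $\beta$ with $\partial_t\beta=\Delta\beta-2\theta$ [13]. For $p\in\mathbb C^n$ put $\beta_p=\beta-\langle Jp,z\rangle$, so that $\nabla\beta_p=J(z-p)^\perp$. A graphical piece of $L_t$ with small slope and small angle is the graph of $f=\frac12(x\cdot y-\beta)$, and
$$\partial_tf=\theta=G(D^2f).\tag{2.2}$$
Thus $\beta$ fixes the additive constants on both sheets at once.

Let $g=(g_+,g_-)$ be a pair of entire functions with Hessians at most $\varepsilon_0$, and let $p$ be the intersection point of their graphs. We define the *jump*
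$$\zeta[g]=\tfrac12(\beta_--\beta_+),\qquad \beta_\pm=(x\cdot\nabla g_\pm-2g_\pm)(p_\pm).$$
Under any variation of the pair, $\dot\beta_\pm=\alpha(\dot p)-2\dot g_\pm(p_\pm)$. Hence
$$\dot\zeta=\dot g_+(p_+)-\dot g_-(p_-).\tag{2.3}$$

**Lemma 2.1** (Graphical flows).

(1) *A solution of (2.2) with $|D^2f|\le\varepsilon_0$ on a parabolic cylinder of radius $r$ satisfies $|\partial^kf|\lesssim_kr^{2-k}$, $k\ge2$, on the half cylinder. The difference $w$ of two such solutions satisfies $|\partial^kw|\lesssim_kr^{-k}\sup|w|$ there.*

(2) *Smooth compactly supported data $h$ with $|D^2h|\le\varepsilon_0$ generate a global smooth solution $\Psi_\tau h$ of (2.2), with the same Hessian bound.*

(3) *For a smooth family $h(\sigma)$ of such data,*
$$|\partial_\sigma\Psi_\tau h(\sigma)|\lesssim\Gamma_\tau*|\partial_\sigma h|,\tag{2.4}$$
*and for $s\le s'\le t$,*
$$|\Psi_{t-s'}h(s')-\Psi_{t-s}h(s)|\lesssim\int_s^{s'}\Gamma_{t-\sigma}*|\partial_\sigma h-G(D^2h)|\,d\sigma.\tag{2.5}$$

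*Proof.* Part (1) follows from the interior estimate of [14] and Schauder theory. Part (2) is the theorem of Chau, Chen and He [1].

For (3), a derivative $v$ of a family of solutions satisfies $\partial_tv=\mathfrak g^{kl}\partial_{kl}v$, where $\mathfrak g$ is the induced metric of the graph. The coordinates $x_k$ solve the heat equation along any mean curvature flow. So in the normal parametrization this equation is $\partial_tv=\Delta v$, and (2.1) gives (2.4). For (2.5), apply the same bound to $v=\partial_\sigma[\Psi_{t-\sigma}h(\sigma)]$. Its value at $t=\sigma$ is $\partial_\sigma h-G(D^2h)$. ∎

**Lemma 2.2** (Normalization). *We have $\theta\to0$ as $(z,t)\to(0,0)$. Given a small $\varepsilon>0$, after a parabolic rescaling the following hold for $-1\le t<0$.*

(a) *$|\theta|\le\varepsilon^n$ in $B_{100}$, and $\int_{L_t}\theta^2e^{-|z|^2/8}\le\varepsilon^{2n}$.*

(b) *If $\Sigma\subset F_t^{-1}(B_r(p))$ is connected and $B_{2r}(p)\subset B_{50}$, then any two points of $\Sigma$ are joined in $F_t^{-1}(B_{2r}(p))$ by a path of length $\lesssim r$.*

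(c) *$F_t^{-1}(B_5)$ is connected and exact. If $B_{2r}(p)\subset B_5$ in (b), then $\operatorname{osc}_\Sigma\beta_p\lesssim r^2$.*

(d) *In $B_5\setminus B_{\varepsilon/4}$ the flow consists of two graphs, with $\|f_\pm\|_{C^2}\le\varepsilon^{n+2}$.*

*Proof.* We use the rescalings of Assumption 1.1. By (2.1), and since the angle and the area ratios are bounded, $\theta\to0$ along them, uniformly on bounded sets up to time $0$. This gives the first claim and (a). By White's theorem, the convergence to the planes is smooth away from the origin.

Part (b) is Neves' argument. For a domain $E$ mapped into $B_{100}$ we have $\operatorname{vol}E\le2\int_E\operatorname{Re}\Omega$. Since $\operatorname{Re}\Omega$ is exact, the Federer–Fleming isoperimetric inequality gives $\operatorname{vol}E\lesssim\operatorname{vol}(\partial E)^{n/(n-1)}$. So there are no closed components in $B_{100}$, and intrinsic balls of radius $r$ have volume $\gtrsim r^n$. By the area ratio bound, $\Sigma$ is covered by boundedly many intrinsic balls of radius $r$ centered on $\Sigma$. This proves (b).

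If $F_t^{-1}(B_5)$ were disconnected, it would have exactly two components for all $t$, each converging to one plane. White's theorem would then bound the curvature near $(0,0)$, a contradiction. By rationality, $\alpha$ has a primitive with values in $\mathbb R$, or in a circle whose length tends to infinity under the rescalings. By (b) its image lies in an arc of bounded length, so it lifts to $\mathbb R$. The oscillation bound follows from (b) and $|\nabla\beta_p|\le|z-p|$.

Finally, the derivatives of $f_\pm$ tend to zero on fixed annuli, so $f_\pm$ are close to constants. Applying (c) on small balls shows that the difference of these constants tends to zero. Subtracting a constant from $\beta$ gives (d). ∎

## 3. Decompositions and outer estimates

Fix an integer $N\ge2$, and set
$$\Lambda=2^{N+4},\qquad\rho_j=2^{-j},\qquad t_j=-\rho_j^2,\qquad I_j=[t_j/2,0].$$
We will choose a small $\delta>0$, and then $\varepsilon$ much smaller than $\delta$. In Sections 3–5, constants may depend on $N$, the planes and the area ratio bound, but not on $j$, $\delta$ or $\varepsilon$. There, $o(1)$ denotes a quantity that tends to zero with $\delta$, uniformly in $j$.

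### 3.1. Fillings

**Definition 3.1.** A *filling of radius $\mu$ at step $j$* is a pair of smooth functions $h_\pm$ on $P_\pm\times[t_j,0)$ with the following properties.

- (F1) $|D^2h_\pm|+|\partial_th_\pm|\le\varepsilon_0$, and $h_\pm=\chi(x/2)f_\pm$ for $|x|\ge1$.
- (F2) The intersection point $q(t)$ of the two graphs satisfies $|q|\le\frac14$ and $|q(t)-q(s)|\le|t-s|^{1/2}$.
- (F3) Over $\{|x|\le2,\ |x-q_\pm(t)|\ge\mu\}$ the graph of $h_\pm$ is a piece of $L_t$, called a *sheet*, and $h_\pm=f_\pm$ there. The rest of $F_t^{-1}(B_2)$, called the *core*, is mapped into $B_{2\mu}(q(t))$.

The sheets are collars, so the core is connected by Lemma 2.2(c).

By Lemma 2.2(d), $h_{0,\pm}=\chi(x/2)(1-\chi(2x/\varepsilon))f_\pm$ is a filling of radius $\mu_0=\varepsilon$ at step $0$. Given a filling $h_j$ of radius $\mu_j$ at step $j$, with curve $q_j$, we define
$$g_j(t)=\Psi_{t-t_j}h_j(t_j),\qquad\zeta_j(t)=\zeta[g_j(t)],\qquad m_j=\mu_j/\rho_j.$$
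We let $p_j(t)$ be the intersection point of the graphs of $g_j(t)$. The functions $g_j$, $p_j$ and $\zeta_j$ are smooth up to $t=0$.

The next filling $h_{j+1}$ will be either the restriction of $h_j$, or a filling of radius $\mu_j/\Lambda$ with $q_{j+1}=p_j$. The choice is made in Section 4. We work under the bootstrap hypothesis
$$\sum_{i\le j}m_i^n\le\delta.\tag{3.1}$$

### 3.2. Outer estimates

On the sheet over $P_\pm$, let $d=|x-p_{j,\pm}(t)|$. We set $g_{-1}=0$, $\zeta_{-1}=0$ and $m_{-1}=\varepsilon$.

**Lemma 3.2** (Outer estimates). *Assume (3.1). There is a constant $R_0$ such that, for $t\in I_j$ and $|x|\le1$, we have $|p_j-q_j|\lesssim\mu_j$ and*
$$|\partial^k(f_\pm-g_{j,\pm})|\lesssim_k\mu_j^nd^{2-n}\min(d,\rho_j)^{-k}\qquad(d\ge R_0\mu_j,\ t<0),\tag{3.2}$$
$$|\partial^k(g_j-g_{j-1})|\lesssim_km_{j-1}^n\rho_j^{2-k},\tag{3.3}$$
$$|\partial_t^k(\zeta_j-\zeta_{j-1})|\lesssim_km_{j-1}^n\rho_j^{2-2k},\tag{3.4}$$
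$$|p_j(0)|\lesssim\mu_j,\qquad\rho_j|p_j'|\lesssim\sum_{i\le j}2^{i-j}m_i^n,\tag{3.5}$$
$$|\zeta_j|\lesssim\mu_j^2.\tag{3.6}$$

*Proof.* **Step 1.** We prove (3.2). Write $\mu=\mu_j$. The source $\partial_th_j-G(D^2h_j)$ has two parts. The outer part is $O(\varepsilon^n)$ and is supported in $2\le|x|\le4$. On $|x|\le\frac32$ it contributes $O(\varepsilon^ne^{-c4^j})$ to (2.5). This is $O(\mu^n)$, because $\mu\ge\varepsilon\Lambda^{-j}$.

The inner part is bounded and supported in $|x-q_{j,\pm}|\le\mu$. Put $d'=|x-q_{j,\pm}(t)|$. By (F2), at time $t-\tau$ this support is at distance at least $d'-\mu-\sqrt\tau$ from $x$. Hence, for $|x|\le\frac32$ and $t\ge t_j$,
$$|h_j-g_j|\lesssim\mu^n+\int_0^\infty\min(1,\mu^n\tau^{-n/2})\,e^{-(d'-\mu-\sqrt\tau)_+^2/8\tau}\,d\tau\lesssim\mu^n(\mu+d')^{2-n}.\tag{3.7}$$
Interpolation with the Hessian bounds gives $|\nabla(h_j-g_j)|\lesssim\mu$ near $q_{j,\pm}$. Transversality then gives $|p_j-q_j|\lesssim\mu$. Now (3.2) follows from Lemma 2.1(1), on cylinders of radius $c\min(d,\rho_j)$.

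**Step 2.** We prove (3.3) and (3.4). For $j=0$ the maximum principle gives $|g_0|\lesssim\varepsilon^n$. Let $j\ge1$, $t\ge\frac34t_j$ and $|x|\le\frac32$. By (2.5),
$$|\Psi_{t-t_j}h_{j-1}(t_j)-g_{j-1}(t)|\lesssim\mu_{j-1}^n\rho_j^{2-n}.$$
The function $(h_j-h_{j-1})(t_j)$ has bounded Hessian and is supported in a ball of radius $O(\mu_{j-1})$. It is therefore $O(\mu_{j-1}^2)$. Applying (2.4) to the segment between the two fillings gives
$$|g_j(t)-\Psi_{t-t_j}h_{j-1}(t_j)|\lesssim\mu_{j-1}^{n+2}\rho_j^{-n}.$$
These bounds and Lemma 2.1(1) give (3.3).

Let $p^\sigma(t)$ be the intersection point for the pair $(1-\sigma)g_{j-1}+\sigma g_j$. By Lemma 2.1(1) and implicit differentiation, $|\partial_t^kp^\sigma|\lesssim_k\rho_j^{1-2k}$ for $k\ge1$. By (2.3),
$$\zeta_j-\zeta_{j-1}=\int_0^1\big[(g_j-g_{j-1})_+(p_+^\sigma,t)-(g_j-g_{j-1})_-(p_-^\sigma,t)\big]\,d\sigma.$$
Differentiating in $t$ gives (3.4).

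**Step 3.** We prove (3.5) and (3.6). Summing (3.3) gives
$$|\partial^kg_j|\lesssim_k\sum_{i\le j}m_i^n\rho_i^{2-k}\qquad(k\ge2).\tag{3.8}$$
The case $k=3$ bounds $p_j'$. If $|p_j(0)|/\mu_j$ were large, only the sheets would come near $(0,0)$. Their curvature is bounded there by (3.2) and (3.8), which contradicts Assumption 1.1. This proves (3.5).

Let $p=p_j(t)$, and let $\beta_\pm$ be the two values that define $\zeta_j(t)$. On the graph of $f_\pm$,
$$\beta_p=(x-p_\pm)\cdot(\nabla f_\pm-y_p)-2(f_\pm-y_p\cdot x)-p_\pm\cdot y_p,$$
where $y_p$ is the $y$-coordinate of $p$. The same expression for $g_{j,\pm}$ equals $\beta_\pm$ at $x=p_\pm$. Hence (3.2) gives, for $R_0\mu\le d\le\rho_j/2$,
$$|\beta_p-\beta_\pm|+d\,|\nabla\beta_p|\lesssim\mu^nd^{2-n}+d^2\sup_{B_{\rho_j}}|D^2g_j|.\tag{3.9}$$
Take $d=R_0\mu$. Applying Lemma 2.2(c) to the core together with the adjacent parts of the sheets gives (3.6). ∎

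### 3.3. The neck

Consider a sequence of normalizations, of steps $j$ satisfying (3.1), and of times $t\in[t_{j+1},0)$. We call it a *small sequence* if $m_j\to0$, and if $p_j/\rho_j$, $\theta$ and $D^2g_j$ tend to zero uniformly on $B_{\rho_j}\times I_j$. By (3.5) and (3.8), every sequence with $\delta\to0$ is small.

**Lemma 3.3** (Neck lemma). *Along a small sequence, consider the flows*
$$\tilde L_s=\mu_j^{-1}\big(L_{t+\mu_j^2s}-p_j(t)\big),\qquad s\le0.$$
*After passing to a subsequence, $\zeta_j(t)/\mu_j^2\to Z\in\mathbb R$, and all the $\tilde L_s$ converge as measures to one stationary integral varifold $\nu$. Outside a fixed ball the convergence is smooth, and $\nu$ consists of graphs over $P_\pm$ of functions that are $O(|x|^{2-n})$, with the corresponding bounds on derivatives. Moreover:*

(1) *$Z=0$ if and only if $\nu=P_+\cup P_-$.*

(2) *If $\int(4\pi\tau)^{-n/2}e^{-|z-w|^2/4\tau}d\nu\ge2$ for some $w$ and some $\tau>0$, then $Z=0$.*

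(3) *Suppose there are Lipschitz functions $0\le\varphi\le1$ on $\tilde L_0$ with $\int|\nabla\varphi|^2\to0$ on compact sets. Suppose that, outside a fixed ball, $\varphi\to1$ on the $+$ sheet and $\varphi\to0$ on the $-$ sheet in $L^2_{\rm loc}$. Then $Z=0$.*

The proof is given in Section 7. It uses only Lemmas 2.2 and 3.2.

## 4. Modulation estimates

**Proposition 4.1** (Modulation estimates). *There is $c_0>0$ such that the following hold under (3.1), if $\delta$ is small.*

(1) $\zeta_j(0)=o(1)\mu_j^2$.

(2) *If $\sup_{[t_{j+1},0]}|\zeta_j|\le c_0\mu_j^2$, there is a filling of radius $\mu_j/\Lambda$ at step $j+1$ with curve $p_j$.*

*Proof assuming Lemma 3.3.* (1) Take any sequence with $\delta\to0$, and let $t=-\mu_j^2$. The Gaussian density at $(0,0)$ is $2$, so $\int_{L_t}\Phi_{0,0}\ge2$. By (3.5), $|p_j(t)|\lesssim\mu_j$. So Lemma 3.3(2) applies, and $\zeta_j(t)=o(\mu_j^2)$. Since $|\zeta_j'|\lesssim\delta$ by (3.4), the claim follows.

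(2) Write $\mu=\mu_j$, and fix $\eta>0$. We claim that the following holds at every $t\in[t_{j+1},0)$, if $c_0$ and $\delta$ are small. The sheets extend as graphs to $d\ge\mu/(2\Lambda)$, the remaining part of the core lies in $B_{\mu/\Lambda}(p_j(t))$, and
$$\mu^{-2}|f-g_j|+\mu^{-1}|\nabla(f-g_j)|+|D^2(f-g_j)|\le\eta\qquad\text{for }\tfrac\mu{2\Lambda}\le d\le2R_0\mu.$$

Otherwise there is a small sequence of counterexamples with $Z=0$. By Lemma 3.3(1) and White's theorem, it converges to $P_+\cup P_-$ smoothly away from the origin. On each sheet, $(f-g_j)/\mu^2$ then converges to a constant, which is zero by (3.2). This is a contradiction.

Now define
$$h_{j+1,\pm}=g_{j,\pm}+\Big(1-\chi\big(2\Lambda(x-p_{j,\pm}(t))/\mu\big)\Big)(f_\pm-g_{j,\pm})\qquad\text{for }d\le2R_0\mu,$$
and $h_{j+1}=h_j$ elsewhere. Property (F3) holds by the claim, and (F2) holds by (3.5). In the modified region, (3.5), (3.8) and $\partial_tf=\theta$ bound $|D^2h_{j+1}|+|\partial_th_{j+1}|$ by $C\eta+o(1)$. This gives (F1) if $\eta$ is small. ∎

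We take $h_{j+1}$ to be this filling whenever the hypothesis of (2) holds. Otherwise we take the restriction of $h_j$. In both cases
$$m_{j+1}\le2m_j,\qquad\mu_{j+1}^2\le c_0^{-1}\sup_{[t_{j+1},0]}|\zeta_j|+\Lambda^{-2}\mu_j^2.\tag{4.1}$$

Define
$$a_j=\zeta_j'(0),\qquad E_j=\sum_{i\le j}2^{(i-j)/2}m_i^2.$$
Since $n\ge3$, we have $\sum_{i\le j}2^{i-j}m_i^n=o(1)E_j$.

**Lemma 4.2** (Dichotomy). *There is $j_*\in\{0,1,\dots,\infty\}$ such that, as long as (3.1) holds,*
$$E_j\le(9/10)^j\varepsilon^2\quad\text{for }j\le j_*,\tag{4.2}$$
$$|a_j|\sim E_j\sim m_j^2\quad\text{and}\quad\sup_{I_j}|\zeta_j(t)-a_jt|=o(1)\mu_j^2\quad\text{for }j\ge j_*.\tag{4.3}$$

*Proof.* Summing (3.4) gives $\rho_j^2|\zeta_j''|=o(1)E_j$. With Proposition 4.1(1), this gives
$$\zeta_j(t)=a_jt+o(1)\rho_j^2E_j\qquad\text{on }I_j.$$
Insert this into (3.6) and (4.1), and recall that $\Lambda\ge16$. Together with (3.4), we obtain
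$$|a_j|\lesssim m_j^2+o(1)E_j,\qquad E_{j+1}\le\tfrac45E_j+C_1|a_j|,\qquad|a_{j+1}-a_j|\lesssim m_j^n=o(1)E_j.\tag{4.4}$$
Let $j_*$ be the first index with $E_j\le10C_1|a_j|$. For $j<j_*$ we have $E_{j+1}\le\frac9{10}E_j$, which gives (4.2).

If $E_j\le10C_1|a_j|$, then $E_{j+1}\le9C_1|a_j|\le10C_1|a_{j+1}|$. So this inequality persists for $j\ge j_*$. Combined with the first bound in (4.4) and $m_j^2\le E_j$, it gives (4.3). ∎

## 5. Dissipation estimates

For $j\ge j_*$, the errors $m_j^n$ are not yet known to be summable. We sum them using the variance of the angle,
$$V(t)=\min_{b\in\mathbb R}\int_{L_t}(\theta-b)^2\Phi_{0,0}.$$

**Proposition 5.1** (Dissipation estimates). *Assume (3.1), with $\delta$ small. Then*
$$V(t_{j+1})\lesssim E_j^2.\tag{5.1}$$
*If $j\ge j_*$, then also*
$$V(t_{j+1})-V(t_{j+2})\gtrsim E_jm_j^n.\tag{5.2}$$

*Proof.* Let $b_{j,\pm}=\partial_tg_{j,\pm}(p_{j,\pm}(0),0)$. By (2.3), $b_{j,+}-b_{j,-}=a_j$. Fix a small $\eta>0$. By (3.2) and (3.8), for $t\in I_j$ and on the part of the $\pm$ sheet where $|x|\le1$ and $d\ge\eta\rho_j$,
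$$|\theta-b_{j,\pm}|\lesssim_\eta o(1)\,(1+|z|/\rho_j)\,E_j.\tag{5.3}$$

**Step 1.** We prove (5.1). Put $b_j=b_{j,+}$ and
$$O_j=\sup\{|\theta-b_j|:\ |z|\le\rho_j,\ t_{j+1}\le t<0\}.$$
Take $|z|\le\rho_{j+1}$ and $t\ge t_{j+2}$. Apply (2.1) to $\theta-b_j$ with $s=t_{j+1}$, and split the integral into three regions.

- The core and the set $d\le\eta\rho_j$ have volume $O(\eta^n\rho_j^n)$. They contribute $O(\eta^nO_j)$.
- The region of (5.3) contributes $O_\eta(E_j)$, since $|a_j|\lesssim E_j$.
- The rest lies outside $B_1$. By Lemma 2.2(a), it contributes $O((\varepsilon^n+|b_j|)e^{-c4^j})$. This is $O(E_j)$, because $\varepsilon^n+|b_j|\lesssim\sum_{i\le j}m_i^n\lesssim2^{j/2}E_j$.

Also $|b_{j+1}-b_j|\lesssim E_j$, by (3.3), (3.5) and (3.8). For a suitable fixed $\eta$ we obtain $O_{j+1}\le\frac12O_j+CE_j$. Since $O_0\lesssim\varepsilon^n$ and $E_j\le\sqrt2E_{j+1}$, induction gives $O_j\lesssim E_j$. The same splitting of $\int_{L_{t_{j+1}}}(\theta-b_j)^2\Phi_{0,0}$ now gives (5.1).

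**Step 2.** We claim that, for $j\ge j_*$ and $t\in[t_{j+1},t_{j+2}]$,
$$\int_{L_t\cap B_{\rho_j}}|\nabla\theta|^2\gtrsim a_j^2\mu_j^{n-2}.\tag{5.4}$$
Otherwise there is a sequence with $\delta\to0$ along which the ratio of the two sides tends to zero. By (4.3), its limit in Lemma 3.3 has $Z\ne0$.

Let $\varphi$ be the truncation of $(\theta-b_{j,-})/a_j$ to $[0,1]$. Then $\int_{B_{\rho_j}}|\nabla\varphi|^2=o(\mu_j^{n-2})$. On $\{d=\rho_j/2\}$, (5.3) shows that $\varphi\to1$ on the $+$ sheet and $\varphi\to0$ on the $-$ sheet. Since $n\ge3$, the Cauchy–Schwarz inequality shows that the spherical means on either sheet satisfy
$$|\bar\varphi(r)-\bar\varphi(\rho_j/2)|^2\lesssim r^{2-n}\int_{B_{\rho_j}}|\nabla\varphi|^2\to0\qquad(R_0\mu_j\le r\le\rho_j/2).$$
With the Poincaré inequality on annuli, this verifies the hypothesis of Lemma 3.3(3). So $Z=0$, a contradiction.

Finally, apply (2.1) to $\theta-b$, where $b$ is the minimizer at time $t_{j+1}$. By (5.4), the decrease of $V$ over $[t_{j+1},t_{j+2}]$ is $\gtrsim a_j^2m_j^{n-2}\sim E_jm_j^n$. This is (5.2). ∎

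**Corollary 5.2.** *If $\varepsilon$ is small, (3.1) holds for all $j$, and*
$$\sum_{i\ge j}m_i^n\lesssim E_j\qquad(j\ge j_*).\tag{5.5}$$

*Proof.* Suppose (3.1) holds up to step $k$. For $j_*\le i\le k$, Proposition 5.1 gives
$$m_i^n\lesssim\sqrt{V(t_{i+1})}-\sqrt{V(t_{i+2})}.$$
Summing, $\sum_{i=j}^km_i^n\lesssim E_j$ for $j\ge j_*$. With (4.2), this gives $\sum_{i\le k}m_i^n\lesssim\varepsilon^2$. Since $m_{k+1}\le2m_k$, (3.1) holds at step $k+1$ if $\varepsilon$ is small in terms of $\delta$. ∎

## 6. Classification of neck pinches

From now on $\delta$ and $\varepsilon$ are fixed. Constants may depend on the solution, and $o(1)$ refers to $j\to\infty$.

**Lemma 6.1** (Identification of the rates). *One of the following holds for large $j$.*

(i) $\mu_j^2\sim\rho_j^2j^{-2/(n-2)}$, *and $|\zeta_j|\sim\mu_j^2$ on $[t_{j+1},t_{j+2}]$.*

(ii) *For an integer $2\le K\le N$ and some $\Omega_K\ne0$, we have $\mu_j^2\sim\rho_j^{2K}$ and*
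$$\zeta_j(t)=\frac{\Omega_K+o(1)}{K!}\,t^K\qquad\text{on }[t_{j+1},t_{j+2}].$$

(iii) $\mu_j^2\lesssim\rho_j^{2N+1}$.

*Proof.* **Step 1.** Suppose $j_*<\infty$, and put $U_j=\sum_{i\ge j}m_i^n$. By (4.3) and (5.5), $U_j-U_{j+1}\gtrsim U_j^{n/2}$. Hence $U_j\lesssim j^{-2/(n-2)}$. Since $a_j\to0$, (4.4) gives $|a_j|\lesssim U_j$.

Conversely, $|a_{j+1}|\ge|a_j|-C|a_j|^{n/2}$. So $|a_j|^{-(n-2)/2}$ grows at most linearly. Thus $|a_j|\sim j^{-2/(n-2)}$, and (4.3) gives (i).

**Step 2.** Suppose $j_*=\infty$. By (4.2), there is $\gamma\in(1,N+\frac12)$ with
$$\mu_j^2\lesssim\rho_j^{2\gamma}.\tag{6.1}$$
Given any such $\gamma$, choose a non-integer $\gamma'$ with
$$\gamma<\gamma'\le\min\big(1+\tfrac n2(\gamma-1),\ N+\tfrac12\big).$$
Then $m_j^n\rho_j^2\lesssim\rho_j^{2\gamma'}$, and (3.4) becomes
$$|\partial_t^k(\zeta_j-\zeta_{j-1})|\lesssim_k\rho_j^{2(\gamma'-k)}\qquad\text{on }I_j.$$
For $k<\gamma'$, the limit $\Omega_k=\lim_j\partial_t^k\zeta_j(0)$ therefore exists, with error $O(\rho_j^{2(\gamma'-k)})$. For $k=\lceil\gamma'\rceil$, summing over the earlier steps gives $|\partial_t^k\zeta_j|\lesssim\rho_j^{2(\gamma'-k)}$ on $I_j$. Taylor's formula yields
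$$\sup_{I_j}\Big|\zeta_j(t)-\sum_{k<\gamma'}\frac{\Omega_k}{k!}t^k\Big|\lesssim\rho_j^{2\gamma'}.\tag{6.2}$$

Suppose one of these coefficients is nonzero, and let $\Omega_K$ be the first. By (3.6) and (6.1), $K\ge\gamma>1$. So $2\le K\le N$. Since $\Lambda^2=4^{N+4}$, iterating (4.1) gives $\mu_j^2\lesssim\rho_j^{2K}$. The reverse bound follows from (3.6). This is (ii).

If all these coefficients vanish, (6.2) and (4.1) give (6.1) with $\gamma'$ in place of $\gamma$. We can multiply $\gamma-1$ by at least $\frac54$ at each repetition, until $\gamma$ reaches $N+\frac12$. So after finitely many repetitions we reach (ii) or (iii). ∎

*Proof of Theorem 1.2.* Since $\sum m_j^n<\infty$, (3.3) shows that $D^2g_{j,\pm}(0,0)$ converges. By (3.8) and (3.5), the oscillation of $D^2g_j$ on $B_{R\rho_j}\times I_j$ tends to zero for every $R$, and $p_j=o(\rho_j)$. With (3.2) and $m_j\to0$, this shows that all rescalings at $(0,0)$ converge to one pair of planes. That pair must be $P_+\cup P_-$. So the tangent flow is unique, and $D^2g_j\to0$ on $B_{\rho_j}\times I_j$. In particular, every sequence with $j\to\infty$ is small.

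Let $t\in[t_{j+1},t_{j+2}]$. The core separates the sheets, so $\lambda(t)\le2\mu_j$. We claim that $\lambda(t)\gtrsim\mu_j$ in cases (i) and (ii).

Otherwise, along some sequence, a closed ball $\bar B_r(w)$ with $r=o(\mu_j)$ separates the two boundary spheres. Let $U$ be the union of the components of its complement that meet the $+$ sphere, and set
$$\varphi=\mathbf 1_U\min\big(1,(|z-w|/r-1)_+\big).$$
Then $\int|\nabla\varphi|^2\lesssim r^{n-2}=o(\mu_j^{n-2})$. A sheet stays connected when a small disc is removed from it, so $\varphi$ satisfies the hypothesis of Lemma 3.3(3). This contradicts $|\zeta_j(t)|\sim\mu_j^2$.

Hence (i) gives the logarithmic regime, (ii) gives the quantized regime, and (iii) gives $\lambda\lesssim|t|^{N/2}$. The function $\lambda$ does not depend on $N$. So if it is in neither of the first two regimes, case (iii) holds for every $N$, and we are in the exotic regime. ∎

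For Theorem 1.3 we use the uniqueness theorem of Imagi, Joyce and Oliveira dos Santos [5]. It states that, for $n\ge3$, a properly embedded exact special Lagrangian in $\mathbb C^n$ that is asymptotic, with decaying potential, to two transverse special Lagrangian planes is a Lawlor neck.

*Proof of Theorem 1.3.* **Step 1: lower bounds.** By Lemma 2.2(b), a path of length $O(\mu_j)$ joins the two sheets. The tangent plane turns by a definite angle along it, so $\mathcal A(t)\gtrsim\mu_j^{-1}$ for $t\in[t_{j+1},t_{j+2}]$. With Lemma 6.1, this proves the first assertion.

Now assume (i) or (ii), and that there is a Lawlor blow-up. For $t\in[t_{j+1},t_{j+2})$ set
$$p(t)=p_j(t),\qquad r(t)=|\zeta_j(t)|^{1/2}\sim\mu_j,\qquad\Sigma_t=r(t)^{-1}(L_t-p(t)).$$
By (3.3) and (3.4), the discontinuities of $p$ and $r$ have size $o(\mu_j)$. So the set $\mathcal X$ of measure limits of $\Sigma_t$ as $t\to0$ is compact and connected. Its elements are dilations of the varifolds in Lemma 3.3, with $Z\ne0$. Let $\mathcal L$ be the Lawlor neck asymptotic to $P_+\cup P_-$ for which the limits of $\beta$ on the two ends differ by $2$.

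**Step 2: $\mathcal L\in\mathcal X$.** Let $(s_i,w_i,r_i)$ be the Lawlor blow-up. On some open subset of a Lawlor neck, the tangent planes are far from both $P_+$ and $P_-$. The corresponding part of $L_{s_i}$ lies in the core. Therefore $r_i+|w_i-p(s_i)|\lesssim\mu_j$.

Suppose $r_i=o(\mu_j)$ along a subsequence. The Gaussian ratios of a Lawlor neck tend to $2$ at large scales. By Huisken's monotonicity, the limit at scale $\mu_j$ then satisfies the hypothesis of Lemma 3.3(2). This contradicts $Z\ne0$.

So $r_i\sim\mu_j$, and a limit of $\Sigma_{s_i}$ contains a Lawlor neck. Both are stationary with density $2$ at infinity, so they coincide. The asymptotics in Lemma 3.3 and (3.9) identify this neck as $\mathcal L$.

**Step 3: $\mathcal X=\{\mathcal L\}$.** Let $\nu\in\mathcal X$ be close to $\mathcal L$. Outside a fixed ball it is smooth. Inside that ball, its Gaussian ratios at a fixed small scale are close to $1$. By White's theorem the convergence to $\nu$ is smooth, and $\nu$ is an embedded exact special Lagrangian. By [5] and the normalization, $\nu=\mathcal L$. So $\mathcal L$ is isolated in the connected set $\mathcal X$. Hence $\Sigma_t\to\mathcal L$, smoothly on compact sets.

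Finally, (3.2) and (3.8) give $\mu_j|A|\lesssim R^{-n-1}+o(1)$ on the sheets where $d\ge R\mu_j$. Therefore $r(t)\mathcal A(t)\to\max_{\mathcal L}|A|$. The remaining claims follow from Lemma 6.1. ∎

## 7. Proof of the neck lemma

*Proof of Lemma 3.3.* **Step 1: the limit.** By (3.6), we may assume that $Z$ exists. In the rescaled flows, $\theta\to0$ locally uniformly. Integrating $(\partial_s-\Delta)\theta^2=-2|H|^2$ against a cutoff gives $\iint|H|^2\to0$ on compact sets.

For a test function $\phi$, the derivative $\frac d{ds}\int_{\tilde L_s}\phi$ is bounded by a multiple of $\int_{\operatorname{supp}\phi}(|H|+|H|^2)$. So all the slices have the same limit $\nu$. Allard's compactness theorem, applied at a time when $\int|H|^2\to0$ locally, shows that $\nu$ is a stationary integral varifold. Its description outside a ball follows from (3.2) and $D^2g_j\to0$. In particular, its blow-down is $P_+\cup P_-$.

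On $\tilde L_0$ put $\tilde\beta=\mu_j^{-2}\big(\beta_p-\frac12(\beta_++\beta_-)\big)$, with the notation of (3.9). Then $\nabla\tilde\beta=Jz^\perp$, and $\tilde\beta$ is locally bounded by Lemma 2.2(c). By (3.9), its limit on the $\pm$ sheet satisfies
$$\tilde\beta=\mp Z+O(|z|^{2-n}),\qquad|\nabla\tilde\beta|\lesssim|z|^{1-n}.\tag{7.1}$$

**Step 2: if $\nu=P_+\cup P_-$, then $Z=0$.** The convergence is smooth away from the origin. So $z^\perp\to0$ there, and $\tilde\beta\to\mp Z$ on the two punctured planes. For every $r>0$, the part of $\tilde L_0$ in $B_r$ is eventually connected, because it is obtained by removing two collars. Lemma 2.2(c) gives $|Z|\lesssim r^2$. Hence $Z=0$.

**Step 3: the Dirichlet principle.** Suppose that $Z=0$, and put $\varphi=0$; or suppose that $\varphi$ is as in (3). We show that $\nu=P_+\cup P_-$.

On a Lagrangian, $z=z^\top-J\nabla\tilde\beta$. So the identity $d(\iota_z\Omega)=n\Omega$ restricts to
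$$\operatorname{div}\big(e^{i\theta}(z^\top-i\nabla\tilde\beta)\big)=ne^{i\theta}.\tag{7.2}$$
Its imaginary part gives, for every compactly supported Lipschitz function $\psi$,
$$\int\cos\theta\,\nabla\tilde\beta\cdot\nabla\psi=\int\sin\theta\,(z\cdot\nabla\psi+n\psi).$$
Take $\psi=\chi(z/R)(\tilde\beta-Z+2Z\varphi)$ with $R$ large. The right side tends to zero, and so does the term on the left that contains $\nabla\varphi$. By (7.1), the term that contains $\nabla\chi$ is at most $CR^{-1}R^{1-n}R^{2-n}R^n$ in the limit. Hence
$$\limsup\int_{\tilde L_0\cap B_R}|z^\perp|^2\lesssim R^{2-n}.$$
Letting $R\to\infty$, we find that $z^\perp\to0$ in $L^2_{\rm loc}$.

The real part of (7.2) now gives $\int(z\cdot D\phi+n\phi)\,d\nu=0$ for all $\phi\in C_c^\infty(\mathbb C^n)$. So $\nu$ is a cone, and it equals its blow-down $P_+\cup P_-$. Together with Step 2, this proves (1) and (3).

**Step 4: proof of (2).** The Gaussian ratio of the stationary varifold $\nu$ about $w$ is nondecreasing in $\tau$, and it tends to $2$. Under the hypothesis it is constant for large $\tau$. The equality case of the monotonicity formula shows that $\nu$ is a cone about $w$. So $\nu=w+(P_+\cup P_-)$. The asymptotics of $\nu$ force $w\in P_+\cap P_-=\{0\}$, and Step 2 gives $Z=0$. ∎
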